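# Global classical solutions of the Shigesada–Kawasaki–Teramoto system in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two-species Shigesada–Kawasaki–Teramoto system has a unique global classical solution for nonnegative data of any size, in every dimension, and for all nonnegative self- and cross-diffusion coefficients. The system need not be triangular.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$, $n\ge1$, be a smooth bounded domain. The system of [SKT] is
$$
\begin{aligned}
u_t&=\Delta[(d_1+a_{11}u+a_{12}v)u]+f_1, & f_1&=u(r_1-b_{11}u-b_{12}v),\\
v_t&=\Delta[(d_2+a_{21}u+a_{22}v)v]+f_2, & f_2&=v(r_2-b_{21}u-b_{22}v),
\end{aligned}\tag{1}
$$
with homogeneous Neumann boundary conditions.

**Theorem.** *Let $d_1,d_2>0$ and $a_{ij},b_{ij},r_i\ge0$. Assume that $b_{11}b_{22}>0$, or that $f_1\equiv f_2\equiv0$. Let $q_0>n$, $q_0\ge2$. For all nonnegative initial data in $W^{1,q_0}(\Omega)$, system (1) has a unique nonnegative solution*
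$$u,v\in C([0,\infty);W^{1,q_0}(\Omega))\cap C^\infty(\overline\Omega\times(0,\infty)).$$

### Previous results

Local classical solutions are due to Amann [Am], and global weak solutions to Chen and Jüngel [CJ].

In the *triangular* case $a_{21}=0$, global classical solutions were obtained for $n=2$ by Lou, Ni and Wu [LNW], and for $a_{11}>0$ in every dimension by Hoang, Nguyen and Phan [HNP]. Without self-diffusion, Desvillettes and Trescases [DT] constructed weak solutions in every dimension. Bouton, Desvillettes and Dietert [BDD] constructed strong solutions for $n\le4$.

For the *full* system, $a_{12}a_{21}>0$, the global regularity results known to us require one of the following:

- smallness [De, DM];
- $d_1=d_2$, with $n=1$ [Ki] or with $n\le3$ and $\Omega$ convex [LW];
- $n=2$ and enough self-diffusion [Ya];
- dominant self-diffusion or special relations among the coefficients [Kü, LN, Le].

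For general positive coefficients, only partial regularity was known even for bounded solutions [BRZ]. The alternative between global existence and blow-up for the full system is described in [HNP] as "vastly open, even for $n=2$".

The Theorem settles this problem. It also settles the triangular problem without self-diffusion for $n\ge5$. Our bounds hold on finite time intervals, and we make no claim about $t\to\infty$.

### Method

We treat the diffusion flux as the flux of a $2\times2$ system of conservation laws, and use Riemann invariants [CCS] and Lax entropies [La]. See [Kü] for invariant regions for (1), and [CJZ] for another construction of entropies for cross-diffusion systems.

One Riemann invariant turns out to be an explicit supremum of affine functions (§3). Integrating over these functions, in the spirit of the kinetic formulation [LPT], gives convex entropies of any degree. They confine large values of the solution to the neighbourhood of a ray (§4), on which (1) becomes a porous medium equation (§5). Without self-diffusion we use a separation of time scales instead (§6). Section 7 treats the triangular case. Finally, a Liouville theorem turns boundedness into smoothness (§8).

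## 2. Preliminaries

Put $U=(u,v)$ and $s=u+v$. Write (1) as $U_t=\Delta F(U)+f(U)$, and let $A=DF$. Here $D$ differentiates in $U$, and $\nabla$ in $x$.

By [Am] there is a unique maximal solution in the stated class on an interval $[0,T)$, and $\|U(t)\|_{W^{1,q_0}}$ is unbounded if $T<\infty$. **We assume $T<\infty$, and bound first $U$ and then $\nabla U$.** Constants may depend on $T$ and the data, but not on $t<T$ or on scaling parameters.

If one component vanishes identically, the problem is a classical scalar one. Otherwise, by the strong maximum principle and a time shift, we may assume that $u,v$ are smooth and positive on $\overline\Omega\times[0,T)$. We have
$$\sup_{t<T}\int_\Omega s\le C,\qquad |f_1|\le C(1+s)u,\qquad |f_2|\le C(1+s)v.\tag{2}$$

**The boundary.** Even reflection in boundary normal coordinates extends $U$ to a solution, $C^2$ in $x$, on the double of $\Omega$. This is a closed manifold with a Lipschitz metric. Local arguments take place in charts of uniform size, and $\Delta$ and $\operatorname{div}$ refer to this metric. Under blow-up the metric converges to the Euclidean one, locally in the Lipschitz norm. Boundary points therefore need no separate treatment.

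We write $Q_r=B_r\times(-r^2,0]$, and $\langle\cdot\rangle_Q$ for the mean over $Q$. A function on $\mathbb R^n\times(-\infty,0]$ is called *ancient*.

**Linear theory.** We use the following standard results.

- The De Giorgi–Nash–Moser estimates and Gaussian bounds for $y_t=\operatorname{div}(\lambda\nabla y)$, $c\le\lambda\le C$ [LSU, Mo, Ar]. In particular, bounded ancient solutions are constant.
- The Krylov–Safonov Hölder and weak Harnack estimates, with source in $L^{n+1}$ [Li].
- Interior $W^{2,1}_q$ estimates, for parabolic systems with continuous coefficients [LSU], and for scalar equations with coefficients uniformly continuous in $x$ and measurable in $t$ [Kr].

**Entropies.** For a function $\eta(U)$ put $\mathcal D_\eta(\xi)=\xi\cdot D^2\eta\,A\xi$, and $\mathcal D_\eta(\nabla U)=\sum_j\mathcal D_\eta(\partial_jU)$. Then
$$\partial_t\eta(U)-\operatorname{div}(D\eta\,A\nabla U)+\mathcal D_\eta(\nabla U)=D\eta\, f.\tag{3}$$
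We call $\eta$ a *Riemann invariant* if $D\eta\,A=\lambda D\eta$. The flux in (3) is then $\lambda\nabla\eta(U)$. We call $\eta$ a *Lax entropy* if $D^2\eta\,A$ is symmetric. Then $D\eta\,A=D\Theta$ for some function $\Theta$, and the flux is $\nabla\Theta(U)$.

**The full system.** Until §7 we assume $a_{12}a_{21}>0$. Replacing $(u,v)$ by $(a_{21}u,a_{12}v)$, we obtain
$$A=\begin{pmatrix}d_1+2\alpha u+v&u\\ v&d_2+u+2\beta v\end{pmatrix},\qquad \alpha=\frac{a_{11}}{a_{21}},\quad\beta=\frac{a_{22}}{a_{12}}.$$
Set $a=2\alpha-1$, $b=2\beta-1$, $\delta=d_1-d_2$ and $d=\min(d_1,d_2)$.

For $u,v>0$, the matrix $A$ is similar to the symmetric matrix with the same diagonal and off-diagonal entries $\sqrt{uv}$. Its eigenvalues are thus real, distinct, and nondecreasing in $d_1,d_2$. From this form and from $\det A$,
$$d\le\lambda_-<\lambda_+\le C(1+s),\qquad \lambda_-\ge c\,\frac{\alpha u^2+\beta v^2}{1+s}.\tag{4}$$
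The vector $(1,p)$ is an eigenvector exactly when
$$H(p):=up^2+(\delta+au-bv)p-v=0.\tag{5}$$
The positive root $\mathsf p(U)$ corresponds to $\lambda_+=A_{11}+u\mathsf p=A_{22}+v/\mathsf p$.

Lax entropies are the solutions of
$$u\,\eta_{uu}-(\delta+au-bv)\eta_{uv}-v\,\eta_{vv}=0.\tag{6}$$
For a convex Lax entropy the two eigenvectors are $D^2\eta$-orthogonal, so
$$\lambda_-D^2\eta(\xi,\xi)\le\mathcal D_\eta(\xi),\qquad D^2\eta(A\xi,A\xi)\le\lambda_+\mathcal D_\eta(\xi).\tag{7}$$

We also use a variant of the glued entropy of [BRZ]:
$$h=1+(u+d)\log(u+d)+(v+d)\log(v+d)>0.$$
The diagonal entries of $D^2h\,A$ are positive with product at least $1$, and the off-diagonal entries lie in $[0,1)$. Hence $\mathcal D_h$ is positive definite on the closed quadrant.

## 3. An explicit Riemann invariant

In this section $\alpha<1$, and either $\alpha+\beta>0$ or $\delta>0$. Put
$$\Lambda(p)=(1+bp)-(p+a),\qquad p_*=\begin{cases}(1-\alpha)/(1-\beta),&\beta<1,\\ \infty,&\beta\ge1.\end{cases}$$
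Then $\Lambda>0$ on $(0,p_*)$. On this interval let $\psi>0$ and $I$ solve
$$\frac{\psi'}\psi=\frac{1+bp}{p\Lambda},\qquad I'=-\frac1{\Lambda\psi},$$
and define
$$w(p,U)=\frac{pu-v}{\psi(p)}+\delta I(p),\qquad R(U)=\sup_{0<p<p_*}w(p,U).$$
Differentiation gives the key identity
$$\partial_pw=-\frac{H(p)}{p\Lambda\psi}.\tag{8}$$

On $O=\{u,v>0:\mathsf p(U)<p_*\}$ the supremum is therefore attained at $\mathsf p$. So $R$ is smooth on $O$, with $DR=(\mathsf p,-1)/\psi(\mathsf p)$. This covector annihilates $(1,\mathsf p)$, so $R$ is a Riemann invariant for $\lambda_-$.

**Lemma 1.** *On $O$, with $p=\mathsf p(U)$,*
$$\mathcal D_R(\xi)\ge-C\,\frac{(1+p)^2\psi}{p\Lambda}\,|DR\,\xi|^2.\tag{9}$$
*Where $U$ and $p$ are bounded, also $\mathcal D_R(\xi)\ge-C|\xi|\,|DR\,\xi|$.*

*Proof.* We have $H'(p)=up+v/p=\lambda_+-\lambda_-$, and hence
$$D\mathsf p=\frac{(-p(p+a),\,1+bp)}{\lambda_+-\lambda_-}.$$
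With $k_0=(\lambda_+-\lambda_-)/(p\Lambda\psi)$,
$$\frac{d}{dp}\frac{(p,-1)}\psi=\frac{(1,0)}\psi-\frac{\psi'}{\psi}DR=k_0\,D\mathsf p.\tag{10}$$
Thus $\mathcal D_R(\xi)=k_0\pi\pi'$, where $\pi=D\mathsf p\,\xi$ and $\pi'=D\mathsf p\,A\xi$.

Since $(A-\lambda_+)\xi=(p\xi_1-\xi_2)(-u,v/p)$, we get
$$\pi'=\lambda_+\pi+m\,\psi\,DR\,\xi,$$
where $m$ is a convex combination of $p+a$ and $1+bp$. Minimizing in $\pi$ gives (9).

If $\pi\pi'<0$, then $|\pi'|\le|m|\psi|DR\,\xi|$. By (10), also
$$\lambda_-k_0\psi|\pi|\le k_0\psi|\pi'-\lambda_-\pi|=|((A-\lambda_-)\xi)_1|.$$
Multiplying these two bounds gives the second assertion. ∎

We now fix $\psi$ and $I$.

**The case $\alpha=\beta=0<\delta$.** Take $\psi=\sqrt p$ and $I=-\operatorname{artanh}\sqrt p$. Since $H(1)=\delta>0$, the set $O$ is the whole open quadrant, and $\mathsf p$ stays away from $p_*=1$ on bounded sets.

**The case $\alpha+\beta>0$.** Put $p_0=\min(1,p_*)/10$. If $\beta<1$, then
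$$1+bp_*=p_*+a=\frac{1-ab}{1-b}>0.$$
If $\beta\ge1$, then $p\psi'/\psi$ has a limit in $(1,\infty]$ as $p\to\infty$. In both cases:

- $1+bp\ge c(1+p)$ on $(0,p_*)$, and $\psi$ increases from $0$ to $\infty$;
- $\psi\asymp p^\kappa$ near $0$, where $\kappa=1/(1-a)$;
- $p\le C\psi^\vartheta$ on $[p_0,p_*)$ for some $\vartheta\in(0,1)$.

Take
$$I(p)=\int_p^{p_*}\frac{dy}{\Lambda\psi}=\int_p^{p_*}\frac{y}{1+by}\,\frac{\psi'}{\psi^2}\,dy.$$
Then $0<I\le C/\psi$, and $\psi I\to0$ as $p\to0$. So $w\to-\infty$ as $p\to0$, and
$$|w|\le C(1+s)\psi^{\vartheta-1},\qquad|Dw|\le C\psi^{\vartheta-1}\qquad(p\ge p_0).\tag{11}$$
In particular $w\to0$ as $p\to p_*$, and (8) gives
$$w(p)=\int_p^{p_*}J(y)\,\frac{dy}{\Lambda\psi},\qquad J(y)=uy+(\delta+au-bv)-\frac vy.\tag{12}$$
Thus $R>0$ on $O$, and $R=0$ on the rest of the open quadrant.

## 4. Confinement near a ray

In this section $\alpha<1$ and $\alpha+\beta>0$. For large $q$ define
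$$\eta_1(U)=\int_0^{p_*}w(p,U)_+^q\,d\tau,\qquad d\tau=\frac{\psi\,dp}{p\Lambda}=\frac{d\psi}{1+bp}.$$

**Lemma 2.** *The function $\eta_1$ is a convex $C^2$ Lax entropy on the open quadrant, and is nondecreasing in $u$. The following estimates hold locally uniformly in $\delta$.*

(a) $\partial_u^2\eta_1\,\xi_1^2+(1+s)^{-2}\eta_1|\xi|^2\le C\big[D^2\eta_1(\xi,\xi)+(1+s)^{q-2}|\xi|^2\big]$.

(b) $v|\partial_v\eta_1|\le C(\eta_1+(1+s)^q)$. *If $\alpha=0$, then $v|\partial_v\eta_1|\le C(1+s)^{q-1/2}v^{1/2}$.*

(c) *Fix $p_2<p_*$. If $v\le p_2u$ and $s$ is large, then $\eta_1\ge cs^q$, $\partial_u\eta_1\ge cs^{q-1}$ and $D^2\eta_1\ge cs^{q-2}$.*

*Proof.* The integrand vanishes near $p=0$. By (11), the interval $[p_0,p_*)$ contributes $O((1+s)^{q-j})$ to $D^j\eta_1$ for $j\le2$. So $\eta_1\in C^2$. Convexity and monotonicity are clear. By (8), the left side of (6) equals
$$q(q-1)\int w_+^{q-2}\frac{H}{\psi^2}\,d\tau=-q\int\partial_p(w_+^{q-1})\,dp=0.$$

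We claim that if $p\le p_0$ and $w(p)>0$, then
$$w(p)\le Cw(2p),\qquad v/\psi(p)\le C\big(w(2p)+w(4p)_+\big).\tag{13}$$
In (12), $J$ is increasing, and $dy/(\Lambda\psi)$ gives mass comparable to $p/\psi(p)$ to each of $[p,2p]$, $[2p,4p]$ and $[4p,8p]$. If $J(2p)\le0$, then $w(p)\le w(2p)$. Otherwise
$$w(p)-w(2p)\le CJ(2p)\,p/\psi(p)\le Cw(2p).$$
This is the first inequality. For the second, note that $J(4p)-J(2p)\ge v/(4p)$. So either $J(4p)\ge v/(8p)$, which gives $w(4p)\ge cv/\psi(p)$, or $J(2p)\le-v/(8p)$, which gives $w(2p)\ge cv/\psi(p)$.

(a) Let $d\nu=w_+^{q-2}\psi^{-2}d\tau$, so that $D^2\eta_1(\xi,\xi)=q(q-1)\int(p\xi_1-\xi_2)^2d\nu$. By (13), for $p\le p_0$ the density of $\nu$ at $p$ is at most $C$ times its density at $2p$. Since
$$p^2\xi_1^2+\xi_2^2\le C\big[(p\xi_1-\xi_2)^2+(2p\xi_1-\xi_2)^2\big],$$
we obtain
$$\int_0^{p_0}(p^2\xi_1^2+\xi_2^2)\,d\nu\le CD^2\eta_1(\xi,\xi).$$
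This bounds the first term in (a). If $a>0$, it also bounds the second, because $w\le C(1+s)p/\psi$ on $(0,p_0)$. If $a\le0$, then $w\le C(1+s+|\log p|)$ there, so $\eta_1\le C(1+s)^q$.

(b) We have $v|\partial_v\eta_1|=q\int w_+^{q-1}(v/\psi)\,d\tau$. The first bound follows from (13) and Young's inequality. If $\alpha=0$, then both $w$ and $v/\psi$ are at most $C(1+s)$ where $p\le p_0$ and $w>0$. The second bound then follows from $\int_0^{p_0}\psi^{-1/2}d\tau<\infty$.

(c) On a fixed compact subinterval of $(p_2,p_*)$ we have $w\ge cs-C$. ∎

Let $e=(1,p_*)/(1+p_*)$, with $e=(0,1)$ if $\beta\ge1$. Let $F_\infty$ be the quadratic part of $F$. Then $F_\infty(e)=\mu e$ with $\mu>0$. The matrix $DF_\infty(e)$ has distinct positive eigenvalues, with eigenvectors $e$ and some $e'$.

Define $\mathsf Q(xe+ye')=x^2+y^2$. For $q\ge2$, the Hessian of $\mathsf Q^{q/2}$ at $e$ is diagonal and positive in the basis $e,e'$. By homogeneity and continuity there is an open cone $\mathcal C_q\ni e$ such that
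$$\mathcal D_{\mathsf Q^{q/2}}(\xi)\ge cs^{q-1}|\xi|^2\qquad\text{for }U\in\mathcal C_q,\ s\text{ large}.\tag{14}$$

**Proposition 3.** *$R(U)$ is bounded on $\Omega\times[0,T)$. Moreover, for every $\varepsilon>0$,*
$$|U-se|\le\varepsilon s+C_\varepsilon.\tag{15}$$

*Proof. Step 1: an entropy of degree $q$.* Let $\bar r=\max(r_1,r_2)$ and $0<\sigma<1$. Put $\delta(t)=(\delta+\sigma)\exp(\bar r(t-T))$, and choose $t_0<T$ so that $\sigma/2\le\delta(t)-\delta\le2\sigma$ on $[t_0,T]$.

From now on $\eta_1$ is built with $\delta(t)$ in place of $\delta$. It is a Lax entropy for the matrix obtained from $A$ by adding $\delta(t)-\delta$ to $d_1$. By (7), Cauchy–Schwarz and Lemma 2(a),
$$\mathcal D_{\eta_1}(\xi)\ge\lambda_-D^2\eta_1(\xi,\xi)-C\sigma\big[D^2\eta_1(\xi,\xi)+(1+s)^{q-2}|\xi|^2\big].$$

If $\beta<1$, define $\eta_2$ in the same way with the species exchanged. The exchange gives the same ray. If $\beta\ge1$, put $\eta_2=0$.

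Let $\eta_0$ be $\mathsf Q^{q/2}$ times a $0$-homogeneous cutoff. Shrinking $\mathcal C_q$ if necessary, we take the cutoff equal to $1$ on $\mathcal C_q$ and supported in a cone where $\lambda_-\ge cs$. Set
$$\eta=\eta_1+\eta_2+\varepsilon\eta_0+Kh,\qquad\Xi=\eta_1+\eta_2+(1+s)^q.$$

Choose $\varepsilon$ so small that, for large $s$ outside $\mathcal C_q$, Lemma 2(c) absorbs $\varepsilon\mathcal D_{\eta_0}$. Inside $\mathcal C_q$ use (14). Then choose $K$ large to handle bounded $s$, and finally choose $\sigma$ small. We obtain $\eta\asymp\Xi$ and
$$\mathcal D_\eta(\xi)\ge c\lambda_-\big[D^2(\eta_1+\eta_2)(\xi,\xi)+(1+s)^{q-2}|\xi|^2\big]\ge c\lambda_-\Big[\frac{|D\Xi\,\xi|^2}{\Xi}+\frac{\Xi\,|\xi|^2}{(1+s)^2}\Big].\tag{16}$$
The last step uses Cauchy–Schwarz in $d\tau$ and Lemma 2(a).

*Step 2: the reaction terms.* Let $\mathcal S=\partial_t\eta+D\eta\,f$, where $\partial_t$ is the explicit time derivative. If $f\equiv0$, then $\mathcal S=0$ and $\int\eta$ decreases. So assume $b_{11}b_{22}>0$.

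Since $w$ is linear in $(U,\delta)$, we have $\partial_t\eta_1+\bar r\,D\eta_1\,U=\bar rq\,\eta_1$. Hence
$$\partial_t\eta_1+D\eta_1f\le\bar rq\,\eta_1-b_{11}u^2\partial_u\eta_1+C(1+s)v|\partial_v\eta_1|.$$
By Lemma 2(b), $\mathcal S\le C(1+s)\Xi$ everywhere.

If $\alpha=0$, we have the better bound $\mathcal S\le C\Xi$ in a narrow cone around the $u$-axis. Indeed, for large $s$ in that cone $\eta_0=\eta_2=0$, and by Lemma 2(b),(c) the last two terms above have negative sum. The same holds near the $v$-axis if $\beta=0$.

By (4), for each large $L$ there is therefore a cutoff $\zeta(U)$, supported in $\{s\ge L,\ \lambda_-\ge cs\}$, with $|D\zeta|\le C/s$ and
$$\mathcal S\le C_L\Xi+CZ^2,\qquad Z=\zeta\sqrt{s\Xi}.$$
Here $c,C$ do not depend on $L$. By (16), $|\nabla Z|^2\le C\mathcal D_\eta(\nabla U)$. By (2), $Z(t)$ vanishes outside a set of measure $C/L$.

For large $L$, the Sobolev–Poincaré inequality absorbs $C\int Z^2$ into $\int\mathcal D_\eta(\nabla U)$. Thus $\frac d{dt}\int\eta\le C\int\eta$, and $\int\eta$ is bounded on $[t_0,T)$.

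*Step 3: integrability of the source for $R$.* Since $q$ is arbitrary, $s\in L^\infty(0,T;L^q)$ for all finite $q$. Put
$$g=\mathbf 1_{O}\,(1+s)\,\frac{\mathsf pu+v}{\psi(\mathsf p)},$$
so that $|DR\,f|\le Cg$ on $O$. We have $g\le C(1+s)^2$ unless $a>0$ and $\mathsf p\le p_0$.

In that remaining case $\kappa>1$ and $g\le C(1+s)^2\mathsf p^{1-\kappa}$. On $[\mathsf p,2\mathsf p]$ the original $w$ is nonnegative, so the perturbed one is at least $\sigma I/2\ge c\,\mathsf p^{1-\kappa}$. Therefore $\eta_1\ge c\,\mathsf p^{\kappa-(\kappa-1)q}$. In all cases, $g\in L^\infty(0,T;L^q)$ for every finite $q$.

*Step 4: the bound on $R$.* We claim that for large $k$ the coefficient in (9) is at most $K\lambda_-$ on $\{R\ge k\}$, for some $K$. Fix $p_1\in(0,p_*)$ with $p_1+a>0$, and write $p=\mathsf p(U)$. By (5),
$$v(1+bp)=p\big(u(p+a)+\delta\big),\qquad pu-v=\frac{p(u\Lambda-\delta)}{1+bp}.$$

Suppose $p\le p_1$. It suffices to bound $\psi/p$, which is immediate if $a\ge0$. If $a<0$, then $R\le C(1+u)$, so $u$ is large. The first identity then forces $p\ge|a|/2$.

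Suppose $p\ge p_1$. The second identity gives $k\le R\le C(1+u\Lambda)/\psi$, so $\psi\le Cu\Lambda$ for large $k$. The coefficient in (9) is then at most $Cpu\le C\lambda_+\le C(1+s)$. Moreover, $H(p_1)\le0$ gives $u\le C(1+v)$. If $\beta=0$, then $H(p_*)>0$ gives $v\le C(1+u)$. So $\lambda_-\ge c(1+s)$ by (4). This proves the claim.

By (3), the function $Y=\exp(K(R(U)-k)_+)$ satisfies, in the weak sense,
$$Y_t-\operatorname{div}(\lambda_-\nabla Y)\le CgY.$$
Moser iteration on the whole domain needs only $\lambda_-\ge d$ and $g\in L^\infty L^q$ with $q>\max(1,n/2)$. It shows that $Y$, and hence $R(U)$, is bounded.

By the definition of $R$, we get $pu-v\le C_p$ for every $p<p_*$. Together with the symmetric statement when $\beta<1$, this gives (15). ∎

## 5. Boundedness when $\alpha+\beta>0$

### 5.1. An ε-regularity lemma

Call a set $\mathcal K$ of states *admissible* if some $\eta$ satisfies $c\le D^2\eta\le C$ on the convex hull of $\mathcal K$, and $\mathcal D_\eta(\xi)\ge c(1+s)|\xi|^2$ on $\mathcal K$. Bounded sets are admissible, with $\eta=h$. Sets satisfying (15) are admissible by (14), with $\eta=\mathsf Q+Kh$.

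Suppose $M\ge1$ and $s\le M$ up to time $t_0$. The *fast rescaling*
$$V(x,t)=M^{-1}U(x_0+\rho x,\ t_0+\rho^2t/M)$$
satisfies
$$V_t=\Delta F_M(V)+G,\qquad F_M(V)=M^{-2}F(MV),\qquad V_1+V_2\le1,\tag{17}$$
with $|G_i|\le C\rho^2V_i$. The next lemma is a version of the partial regularity argument of [GS, BRZ] that is uniform in $M$.

**Lemma 4.** *Consider classical solutions of (17) in $Q_1$ with $|G|\le1$, such that $MV$ takes values in a fixed admissible set. Put $\omega=V_1+V_2+1/M$.*

(a) *These solutions are precompact in $L^2(Q_{1/2})$, and $\iint_{Q_{1/2}}\omega|\nabla V|^2\le C$.*

(b) *Let $V_0\ge0$ be a constant state at which the eigenvalues of $DF_M$ are at least $c_0>0$. If $\varepsilon=\|V-V_0\|_{L^2(Q_1)}+\|G\|_\infty$ is small enough, then $|V(0,0)-V_0|\le C\varepsilon$. The threshold and $C$ do not depend on $M$.*

*Proof.* Let $\bar V=\langle V\rangle_{Q_r}$ and $W=V-\bar V$. Put $E(r)=\langle|W|^2\rangle_{Q_r}^{1/2}$ and $\mathcal E=E(r)+r^2\|G\|_\infty$. Apply (3), with a cutoff, to $M^{-2}\eta(MV)$ minus its tangent plane at $\bar V$. Since $|DF_M|\le C\omega$,
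$$\sup_{-r^2/4<t\le0}\langle|W(t)|^2\rangle_{B_{r/2}}+r^2\langle\omega|\nabla V|^2\rangle_{Q_{r/2}}\le C\mathcal E^2.\tag{18}$$

For any two states $V,V'$,
$$|\omega V-\omega'V'|\ge c\max(\omega,\omega')\,|V-V'|.\tag{19}$$
To see this, first sum the components to bound $\omega'|\omega-\omega'|$. Then use $\omega'(V-V')=\omega V-\omega'V'-(\omega-\omega')V$, and symmetry.

(a) By (18), $\omega V$ is bounded in $L^2H^1$. By (19), $V$ is a uniformly Hölder function of $\omega V$. Also $V_t$ is bounded in $L^2H^{-1}$. The Aubin–Lions argument applies.

(b) Suppose the eigenvalues of $\bar A=DF_M(\bar V)$ are at least $c_0/2$. Then $\bar\omega\ge c$, so $|W|\asymp|\omega V-\bar\omega\bar V|$. The parabolic Sobolev inequality, (18) and the boundedness of $W$ give
$$\langle|W|^4\rangle_{Q_{r/2}}^{1/2}\le C\mathcal E^{1+\nu}$$
for some $\nu>0$.

Since $F_M$ is quadratic, $W_t=\bar A\Delta W+\Delta N+G$ with $|N|\le C|W|^2$. Let $Z$ solve this linear system on the whole space, with zero initial data and with $N,G$ replaced by zero outside $Q_{r/2}$. The matrices $\zeta(i\tau+\zeta\bar A)^{-1}$, for $\zeta>0$ and $\tau\in\mathbb R$, are uniformly bounded. The spectral theorem and Plancherel's theorem therefore give
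$$\|Z\|_{L^2(Q_{r/2})}\le C\|N\|_{L^2(Q_{r/2})}+Cr^2\|G\|_{L^2(Q_{r/2})}.$$
The difference $W-Z$ solves the homogeneous system in $Q_{r/2}$. Interior estimates give, for $\theta<1/4$,
$$E(\theta r)\le C\theta E(r)+C_\theta\big(\mathcal E^{1+\nu}+r^2\|G\|_\infty\big).$$

Fix $\theta$ small. For small $\varepsilon$, induction gives $E(\theta^j)\le C\varepsilon\theta^{j/2}$. The means then stay within $C\varepsilon$ of $V_0$, so the hypothesis on $\bar A$ persists. They converge to $V(0,0)$. ∎

### 5.2. The case $\min(\alpha,\beta)<1$

We may assume $\alpha<1$. Suppose $U$ is unbounded. Take points $(x_0,t_0)$ at which $s$ attains its running maximum $M\to\infty$, and rescale as in (17).

The mean $\langle V_1+V_2\rangle_{Q_1}$ tends to $1$ as $\rho\to0$. By (2), it is $O(M^{-1/2})$ for $\rho=M^{-1/(2n)}$. Choose $\rho\le M^{-1/(2n)}$ so that it equals $1/2$.

By Lemma 4(a) and (15), a subsequence of the $V$ converges in $L^2_{\rm loc}$ to $\bar se$, where $0\le\bar s\le1$ is an ancient weak solution of
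$$\bar s_t=\mu\Delta(\bar s^2).$$
Bounded weak solutions of the porous medium equation satisfy an interior Hölder estimate depending only on their supremum [DF]. Applied on $Q_r$ with $r\to\infty$, it shows that $\bar s$ is constant. So $\bar s=1/2$.

Lemma 4(b) now gives $V(0,0)\to e/2$. This contradicts $(V_1+V_2)(0,0)=1$.

### 5.3. The case $\alpha,\beta\ge1$

Here there are bounded invariant regions; compare [Kü]. Assume $\delta\ge0$, and let $\Sigma=\{0\}\times[0,\delta/b]$. The negative root $p$ of (5) is smooth, finite and negative on the closed quadrant minus $\Sigma$. For large $s$, $|p|\asymp1$.

Differentiating (5) along an integral curve of $dv/du=p$ gives
$$\frac{d^2v}{du^2}=\frac{p^2\,[(1-a)+(b-1)p]}{up^2+v}\le0,$$
with strict inequality unless $\alpha=\beta=1$.

By concavity, the curve through any point outside $\Sigma$ reaches the $u$-axis at some point $(k,0)$ with $k>0$. Followed to the left, it has bounded slope. By (5), it therefore meets the $v$-axis outside $\Sigma$. Define $R=k$ on this curve, and $R=0$ on $\Sigma$.

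Then $R$ is continuous, $u\le R$ and $v\le aR+\delta$. Off $\Sigma$ it is a smooth Riemann invariant for $\lambda_+$, and $DR$ is a positive multiple of $(|p|,1)$. Concavity of the level curves means that
$$\mathcal D_R\ge0\ \text{ on }\ker DR,\quad\text{strictly unless }\alpha=\beta=1.\tag{20}$$

For large $s$ we have $DR\,f\le0$. By (3) and (20), $\partial_tR(U)\le0$ at any spatial maximum where $R(U)$ is large. Hence $U$ is bounded.

## 6. Boundedness when $\alpha=\beta=0$

Assume $\delta\ge0$, and put $z=u-v$ and $P=uv$. We use the same letters for rescaled solutions. The two relevant systems are
$$U_t=\Delta(P+d_1u/M,\ P+d_2v/M)+G\quad\text{(fast)},$$
$$U_t=\Delta(MP+d_1u,\ MP+d_2v)+G\quad\text{(slow)}.$$
A *fast* or *slow solution* is a positive classical solution of the corresponding system with $s\le1$, $|G_1|\le Cu$ and $|G_2|\le Cv$.

The rescaling (17) is a fast solution. The *slow rescaling* $M^{-1}U(x_0+\rho x,t_0+\rho^2t)$ is a slow solution if $\rho\le M^{-1/2}$ or $f\equiv0$. If $U$ is fast, then $U(x/\sqrt M,t)$ is slow.

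Since $s=\sqrt{z^2+4P}$, slow solutions satisfy
$$z_t=\operatorname{div}\Big(\mathsf a\nabla z+\frac\delta s\nabla P\Big)+G_1-G_2,\qquad\mathsf a=\frac{d_1u+d_2v}s\in[d_2,d_1],\tag{21}$$
$$P_t=Ms\,\Delta P+d_1v\Delta u+d_2u\Delta v+vG_1+uG_2.\tag{22}$$

The first lemma shows that $z$ barely moves on the fast time scale.

**Lemma 5.** *Slow solutions in $Q_4$ satisfy $\iint_{Q_2}|\nabla U|^2\le C$. Moreover, as $\tau+1/M\to0$, uniformly among such solutions,*
$$\sup_{-\tau\le t\le0}\int_{B_1}|z(t)-z(0)|^2+\int_{-\tau}^0\!\int_{B_1}|\nabla U|^2\longrightarrow0.$$

*Proof.* The function $u\log u+v\log v$ is a bounded Lax entropy for the slow system. Its dissipation is at least $M|\nabla P|^2/P$, and
$$\Theta=d_1u\log u+d_2v\log v+M(P\log P+P)=O(M).$$
So (3), with a spatial cutoff, gives
$$\int_{t_1}^{0}\!\int_{B_3}|\nabla\sqrt P|^2\le C(|t_1|+1/M).\tag{23}$$
Note that $|\nabla P|/s\le|\nabla\sqrt P|$ and $|\nabla U|\le C(|\nabla z|+|\nabla\sqrt P|)$. The energy estimate for (21) now gives the first assertion.

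Consequently some $t_1\in[-\sqrt\tau,-\tau]$ satisfies $|t_1|\int_{B_2}|\nabla z(t_1)|^2\le C/|\log\tau|$. Test (21) on $[t_1,0]$ with $(z-z(t_1))\phi^2$, where $\phi$ is a spatial cutoff. By (23), the quantity in the statement is at most
$$C|t_1|\Big(1+\int_{B_2}|\nabla z(t_1)|^2\Big)+\frac CM,$$
which tends to zero. ∎

**Lemma 6.** *Given $c_0\in(0,1)$, there is $\varepsilon_0>0$ such that, for large $M$, either of the following conditions implies $s\ge c_0/2$ on $Q_{1/2}$:*

(a) *$U$ is a fast solution and $|\{P<c_0^2\}\cap Q_1|\le\varepsilon_0$;*

(b) *$\delta>0$, $U$ is a slow solution, and $|\{z>-2c_0\}\cap Q_1|\le\varepsilon_0$.*

*Proof.* Let $\delta'=\delta/M$ and $k\in[-3c_0/2,-c_0]$. In case (a) put
$$w=-u\tan\tau-v\cot\tau+\delta'\tau,$$
$$\eta=\int_0^{\pi/2}(w-k)_+^3\,d\tau,\qquad\Theta=\int_0^{\pi/2}(w-k)_+^3\,(u\sec^2\tau+d_2/M)\,d\tau.$$
In case (b) put
$$w=u\tanh\tau-v\coth\tau-\delta'\tau,$$
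$$\eta=\delta'\int_0^\infty(w-k)_+^3\,d\tau,\qquad\Theta=\delta'\int_0^\infty(w-k)_+^3\,(Mu\operatorname{sech}^2\tau+d_2)\,d\tau.$$

In both cases $w\to-\infty$ at the endpoints, and
$$uw_u^2-(\delta'-u+v)w_uw_v-vw_v^2=-\partial_\tau w.$$
As in Lemma 2, $\eta$ is a convex Lax entropy for the rescaled system. Let $A$ now denote the matrix of that system. Direct differentiation gives $\Theta_v=(D\eta\,A)_2$. Both $\eta$ and $\Theta$ vanish for large $v$, so $D\Theta=D\eta\,A$.

Let $Z=\sup_\tau w$. Uniformly on $\{s\le1\}$, we have $Z=-2\sqrt P+o(1)$ in (a), and $Z=z+o(1)$ in (b). On $\{w>k\}$ the quantity $u|w_u|+v|w_v|$ is bounded, and in (b) also $\tau\le C/\delta'$. Hence
$$\eta+\Theta+|D\eta\,G|\le C\,\mathbf 1_{\{Z>k\}}.$$
For $\Theta$ in (a), use the variable $y=u\tan\tau$.

Put $\zeta=\Theta$ in (a), and $\zeta=\eta$ in (b). We claim that
$$\eta,\ \zeta\ge c\,(Z-k)_+^4.$$
In (b) this follows from $\partial_\tau w\ge-\delta'$. For $\Theta$ in (a) it follows from $\partial_yw\ge-1$. For $\eta$ in (a), use $\partial_\tau w\ge-C$ on $(0,\pi/3]$ if the maximizer is at most $\pi/4$, and $\partial_\tau w\le C$ on $[\pi/6,\pi/2)$ otherwise.

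By Cauchy–Schwarz, $|D\eta\,\xi|^2\le C\eta\,D^2\eta(\xi,\xi)$. We have $\lambda_+\le C$ in (a) and $\lambda_-\ge d_2$ in (b). So (7) gives $|D\zeta\,\xi|^2\le C\mathcal D_\eta(\xi)$ in both cases. Thus
$$\eta_t-\Delta\Theta+c|\nabla\zeta|^2\le C\,\mathbf 1_{\{Z>k\}}.$$

Now apply De Giorgi's iteration. Take levels $k_j$ increasing dyadically from $-3c_0/2$ to $-c_0$, and radii $r_j$ decreasing dyadically from $1$ to $1/2$. Let $Y_j=|\{Z>k_j\}\cap Q_{r_j}|$.

At level $k_j$, testing with a cutoff bounds $\sup_t\int\eta$ and $\iint(\zeta^2+|\nabla\zeta|^2)$ on an intermediate cylinder by $C4^jY_j$. On $\{Z>k_{j+1}\}$, both $\eta$ and $\zeta$ are at least $c16^{-j}$. Chebyshev's and Sobolev's inequalities on time slices give $Y_{j+1}\le C^{j+1}Y_j^{1+\nu}$ for some $\nu>0$.

Since $Y_0\le\varepsilon_0$, for small $\varepsilon_0$ we get $Z\le-c_0$ on $Q_{1/2}$. Finally, $Z\ge-s-o(1)$. ∎

**Lemma 7.** *Fix $c_0>0$ and $q>n+2$. For large $M$, slow solutions with $s\ge c_0$ in $Q_1$ satisfy $|\nabla U|\le C$ in $Q_{1/2}$, and*
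$$\|\nabla^2U\|_{L^q(Q_{1/4})}+\|z_t\|_{L^q(Q_{1/4})}\le C\big(\|\nabla U\|_{L^q(Q_{1/2})}+\|G\|_\infty\big).\tag{24}$$

*Proof.* On $\{s\ge c_0\}$, $U$ is a smooth function of $(z,P)$.

We first show that a gradient bound implies (24). The coefficients $s$ and $\mathsf a$ are then Lipschitz in $x$. We use the scalar $W^{2,1}_q$ estimate after subtracting a weighted spatial mean, so that only the gradient appears on the right.

Apply it to (22) in the time variable $Mt$, and sum over a covering by small cylinders. Apply it also to (21), written in nondivergence form. With $\|\cdot\|_r$ the $L^q(Q_r)$ norm and $r<r'\le1/2$, we get
$$\|\nabla^2P\|_r\le\frac{C}{r'-r}\|\nabla U\|_{r'}+\frac CM\|\nabla^2U\|_{r'}+C\|G\|_\infty,$$
$$\|\nabla^2z\|_r+\|z_t\|_r\le\frac{C}{r'-r}\|\nabla U\|_{r'}+C\|\nabla^2P\|_{r'}+C\|G\|_\infty.$$
Also $|\nabla^2U|\le C(|\nabla^2z|+|\nabla^2P|+|\nabla U|)$. For large $M$, the usual iteration over radii absorbs the term $M^{-1}\|\nabla^2U\|_{r'}$. This proves (24).

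Now suppose that the gradient bound fails along a sequence $M\to\infty$. Maximize $|\nabla U|$ times the parabolic distance to the parabolic boundary of $Q_{3/4}$, and rescale parabolically at the maximum point. We obtain slow solutions on cylinders exhausting $\mathbb R^n\times(-\infty,0]$, with
$$s\ge c_0,\qquad|\nabla U|\le2,\qquad|\nabla U(0,0)|=1,\qquad G\to0.$$
By (24), $\nabla^2U$ and $z_t$ are bounded in $L^q_{\rm loc}$.

In the time variable $Mt$, (22) is uniformly parabolic. Its source has $L^q$ norm $O(M^{1/q-1})$ on each cylinder of fixed size, uniformly for centres $(x,t)$ in a compact set. The Krylov–Safonov estimate on arbitrarily large such cylinders shows that the oscillation of $P$ on unit ones tends to zero. The $W^{2,1}_q$ estimate then gives $\nabla P\to0$ locally uniformly.

Along a subsequence, $z$ and $\nabla z$ converge locally uniformly, and $\mathsf a$ converges weakly-$*$ to some $\bar{\mathsf a}$. By (21), the limit of $z$ is a bounded ancient solution of $z_t=\operatorname{div}(\bar{\mathsf a}\nabla z)$, so it is constant. Thus $\nabla U(0,0)\to0$, a contradiction. ∎

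**Proposition 8.** *If $\alpha=\beta=0$, then $U$ is bounded.*

*Proof.* Suppose not. Let $t_k\uparrow T$, and let $M\to\infty$ be the maximum of $s$ on $\overline\Omega\times[0,t_k]$. All maxima below are taken over this set.

*Step 1: $\max uv=o(M^2)$.* Otherwise $P_*=M^{-2}\max uv\ge2c_0^2>0$ along a subsequence. Take the fast rescaling at a maximum point of $uv$. As in §5.2, choose $\rho\le M^{-1/(2n)}$ with
$$\langle P_*-P\rangle_{Q_1}=\varepsilon_1,\tag{25}$$
where $\varepsilon_1>0$ is small and fixed. By Lemma 6(a), $s\ge c_0/2$ on $Q_{1/2}$.

In the original variables, cover the ball of radius $\rho$ by balls of radius $\rho'=\min(\rho,M^{-1/2})$ with bounded overlap. Apply Lemma 5 to the slow rescaling on each ball, with $\tau=\rho^2/(M\rho'^2)\to0$. In fast variables, the sum of these estimates reads
$$\iint_{Q_1}|z(x,t)-z(x,0)|^2+\frac1M\iint_{Q_1}|\nabla U|^2\longrightarrow0.\tag{26}$$

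Next apply Lemma 7 to $U(x/\sqrt M,t)$ on cylinders of a fixed small radius. It shows that $M^{-1/2}\nabla U$ is bounded on $Q_{3/8}$. By (26), this function tends to zero in $L^q(Q_{3/8})$. Summing (24) over the cylinders, and using $|G|\le C\rho^2$, gives $M^{-1}\nabla^2U\to0$ in $L^q(Q_{1/4})$. Therefore
$$P_t-s\Delta P\to0\quad\text{in }L^q(Q_{1/4}).$$
The function $P_*-P$ is nonnegative and vanishes at the origin. By the weak Harnack inequality, it tends to zero in measure on $Q_{1/8}$.

To extend this to $Q_1$, put
$$y=\sqrt{z^2+4P_*}-s\ge0,\qquad m=\tfrac12\big(\sqrt{z^2+4P_*}+s\big)\in[c_0,2].$$
Then $my=2(P_*-P)$. In the sense of distributions, $s_t-2\Delta P\to0$, and by (26) also $\partial_t\sqrt{z^2+4P_*}\to0$. So a weak-$*$ limit $\bar y\ge0$ satisfies
$$\bar y_t=\Delta(\bar m\bar y)\ \text{ in }Q_1,\qquad c_0\le\bar m\le2,\qquad\bar y=0\ \text{ on }Q_{1/8}.$$

Fix $t_1\in(-1,0)$ and $\ell_1\in(1/16,1)$. Let $\ell(t)$ be affine, with $\ell(t_1)=\ell_1$ and $\ell(0)=1/16$. Put $\chi=(\ell(t)^2-|x|^2)_+$ and $\phi=\exp(Kt)\chi^3$. For large $K$,
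$$\phi_t+\bar m\Delta\phi\ge\exp(Kt)\,\chi\,(K\chi^2-C\chi+24c_0|x|^2)\ge0\quad\text{on }[t_1,0].$$
Thus $\int\bar y\phi\,dx$ is nonnegative, nondecreasing, and zero near $t=0$. Hence $\bar y=0$ in $Q_1$, contradicting (25).

*Step 2: $\max u=o(M)$.* Let $R$ be the invariant of §3 if $\delta>0$. If $\delta=0$, let $R=z$ and $\mathsf p=1$. In both cases $DR=(\sqrt{\mathsf p},-1/\sqrt{\mathsf p})$ and $R\le\sqrt{\mathsf p}\,u$.

At a spatial maximum of $R(U)$, (3) and (9) give $\partial_tR\le DR\,f$. If $R\ge\varepsilon M$ there, then $u\ge\varepsilon M$ and $\sqrt{\mathsf p}\ge\varepsilon$. By Step 1, $v=o(M)$ at that point, so $DR\,f\le0$ for large $M$.

Hence $R\le o(M)$. Letting $p$ approach $1$ in the definition of $R$ gives $z\le o(M)$. Since $u^2=uv+uz$, we get $\max u=o(M)$.

If $\delta=0$, symmetry also gives $\max v=o(M)$, which is absurd. So assume $\delta>0$.

*Step 3.* Take slow rescalings at a maximum point of $s$, with $\rho\le\rho_M$. Here $\rho_M=M^{-1/2}$ if $b_{22}>0$, and $\rho_M=M^{-1/(2n)}$ if $f\equiv0$.

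By Step 2, $u\to0$ uniformly and $v(0,0)\to1$. By Lemma 5 and (21), $z$ is precompact in $L^2_{\rm loc}$. Along a subsequence, $v$ converges to a bounded nonnegative ancient solution of
$$\bar v_t=d_2\Delta\bar v-\gamma\bar v^2,\qquad\gamma=\lim b_{22}\rho^2M.$$
If $\gamma=0$, then $\bar v$ is constant. If $\gamma>0$, comparison with $1/(\gamma(t-t_1))$ and $t_1\to-\infty$ gives $\bar v=0$.

For $\rho=\rho_M$ we therefore have $\langle v\rangle_{Q_1}\to0$; when $f\equiv0$, this follows from (2). So we can choose $\rho\le\rho_M$ with $\langle v\rangle_{Q_1}=1/2$. For this choice $z\to-1/2$ in $L^2_{\rm loc}$.

By Lemmas 6(b) and 7, $z$ is bounded in $W^{2,1}_q$ near the origin. Thus $z(0,0)\to-1/2$, whereas $z(0,0)\to-1$. This is a contradiction. ∎

## 7. Boundedness in the triangular case

By symmetry let $a_{21}=0$. The maximum principle bounds $v$. We first prove that, for some $\gamma>0$ and all small balls,
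$$\sup_{t<T}\int_{B_r}u\le Cr^{n-2+\gamma}.\tag{27}$$

**The case $a_{11}>0$.** This case is due to [HNP], and we include a short argument. Put $y=1+u+a_{12}v/(2a_{11})$. The diffusive flux of $y$ is $A_{11}\nabla y+O(1)\nabla v$, with $A_{11}\asymp y$. For $q\ge4$, the function $\eta=y^q+y^{q-2}v^2+Kv^2$ satisfies
$$\mathcal D_\eta(\nabla U)\ge cy^{q-1}|\nabla y|^2-Cy^{q-2}|\nabla y||\nabla v|+(cy^{q-2}+cK-Cy^{q-3})|\nabla v|^2.$$
This is nonnegative for large $K$. Also $D\eta\,f\le C\eta$. So $u\in L^\infty L^q$ for all finite $q$, which implies (27).

**The case $a_{11}=0$.** Put $m=d_1+a_{12}v$, and solve $\tilde u_t=\Delta(m\tilde u)$ with $\tilde u(0)=u(0)$. By comparison, $u\le C\tilde u$. As in [BDD], introduce $W=\int_0^tm\tilde u$. It satisfies
$$\Delta W=\tilde u-u(0),\qquad W_t=m\,(\Delta W+u(0)).$$
So $W$ is bounded, and is uniformly Hölder continuous by Krylov–Safonov. Testing the first identity with a cutoff at scale $r$ gives (27).

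**Conclusion in both cases.** We have $v_t-\operatorname{div}(A_{22}\nabla v)=f_2$, with $|f_2|\le C(1+u)$. By (27) and the Gaussian bound, the potential of $f_2\mathbf 1_{Q_r}$ is bounded by $C\int_0^{r^2}t^{\gamma/2-1}dt\le Cr^\gamma$. Subtracting this potential and applying Nash's estimate gives
$$\operatorname{osc}_{Q_{\theta r}}v\le C\theta^{\gamma'}\operatorname{osc}_{Q_r}v+Cr^\gamma$$
for some $\gamma'>0$. Hence $v$ is uniformly Hölder continuous.

If $a_{11}=0$, the $W^{2,1}_q$ estimate for $W$ now gives $u\in L^q$ for all finite $q$. In both cases the same estimate applies to $\partial_tF_2=A_{22}(\Delta F_2+f_2)$, and it bounds $\nabla v$. Finally, Moser iteration for
$$u_t\le\operatorname{div}(A_{11}\nabla u+a_{12}u\nabla v)+r_1u$$
bounds $u$.

Thus $U$ is bounded on $\Omega\times[0,T)$ for all values of the coefficients.

## 8. Bounded solutions do not blow up

We need a weak Harnack property that allows a critical drift.

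**Lemma 9.** *Let $Y>0$ be bounded, locally Lipschitz and ancient, with $\inf Y=0$. Let $c\le\lambda\le C$. Assume:*

(i) *$Y_t-\operatorname{div}(\lambda\nabla Y)\ge-g|\nabla Y|$, where $\iint g^2\le Cr^n$ on every parabolic cylinder of radius $r$;*

(ii) *$\sup_{Q_r}Y^{-\varepsilon}\le C_\varepsilon\langle Y^{-\varepsilon}\rangle_{Q_{2r}}$ for all $\varepsilon,r>0$.*

*Then $Y_r(x,t)=Y(rx,r^2t)$ tends to zero locally in measure as $r\to\infty$.*

*Proof.* Test (i) with $\phi^2/Y$, where $\phi$ is a spatial cutoff at scale $r$. For $L=-\log Y$ this gives
$$\frac d{dt}\int L\phi^2+c\int|\nabla L|^2\phi^2\le C\int(|\nabla\phi|^2+g^2\phi^2).$$
Over a time interval of length $O(r^2)$, the right side has integral $O(r^n)$.

This is Moser's logarithmic inequality [Mo]. As there, the weighted Poincaré inequality bounds the mean of $\sqrt{(L(X)-L(X'))_+}$, uniformly over all cylinders, where $X$ ranges over the later half of the cylinder and $X'$ over the earlier half.

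The parabolic John–Nirenberg lemma [Mo] then gives the following. For each compact $S\subset\mathbb R^n\times(-\infty,0)$ there are $\varepsilon,\theta,C>0$, independent of $r$, with
$$\iint_SY_r^\varepsilon\cdot\iint_{Q_\theta}Y_r^{-\varepsilon}\le C.$$
By (ii) and $\inf Y=0$, the second factor tends to infinity. ∎

The use of a scalar subsolution in the next proof follows the regularity theory of diagonal systems [Ca]; see also [LN].

**Proposition 10.** *Every bounded, nonnegative, smooth ancient solution of $U_t=\Delta F(U)$ with bounded gradient is constant, provided that the invariants of §3 (for either order of the species), when defined, are bounded above on its values in the open quadrant.*

*Proof.* In the triangular case, the scalar Liouville theorem shows first that $v$ is constant, and then that $u$ is constant. So consider the full system.

By Lemma 4(a) with $M$ fixed, $\iint|\nabla U|^2\le Cr^n$ on every cylinder of radius $r$. Moreover, along a sequence $r\to\infty$, the functions $U(rx,r^2t)$ converge in $L^2_{\rm loc}$ to a weak solution $\bar U$ with $\nabla\bar U\in L^2_{\rm loc}$.

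*Claim. Almost every value of $\bar U$ lies on the coordinate axes or on one fixed smooth curve that is everywhere tangent to an eigenvector of $A$.*

The claim implies the proposition. The axes are also tangent to eigenvectors, and the gradient of a Sobolev function vanishes almost everywhere on each level set. Hence $A(\bar U)\nabla\bar U=\lambda(x,t)\nabla\bar U$ almost everywhere, with $c\le\lambda\le C$. Each component of $\bar U$ thus solves a scalar divergence equation, and is constant. Lemma 4(b), applied on larger and larger cylinders centred at any given point, shows that $U$ equals this constant.

We now prove the claim. If a component of $U$ vanishes somewhere, it vanishes at all earlier times by the strong maximum principle, and the claim holds. If $\alpha=\beta=\delta=0$, then $u-v$ solves the heat equation and is constant, and again the claim holds. We exclude these cases.

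In each remaining case we choose a Riemann invariant $R$. We put $R_*=\sup R(U)$ and, for small $\varepsilon_1>0$,
$$Y=\min(R_*-R(U),\varepsilon_1).$$
We shall verify (i) with $g=C|\nabla U|$. If $Y$ vanishes somewhere, it then vanishes at all earlier times. Otherwise we verify (ii) and use Lemma 9. Either way, $R(\bar U)=R_*$ almost everywhere off the axes, which proves the claim.

By (3), it suffices to check the following two inequalities where $0<R_*-R<\varepsilon_1$:
$$\mathcal D_R(\xi)\ge-C|\xi|\,|DR\,\xi|,\qquad\mathcal D_R(\xi)\ge-C\,\frac{|DR\,\xi|^2}{R_*-R}.\tag{28}$$
The first gives (i). The second makes $Y^{-K}$ a subsolution for large $K$, and local boundedness of subsolutions gives (ii).

*Case 1: $\min(\alpha,\beta)<1$.* After exchanging the species if necessary, §3 applies and $U$ takes some value in $O$. The only exception is when $\alpha,\beta<1$ and $\mathsf p(U)\equiv p_*$. Then $U$ lies on the line $H(p_*)=0$, whose direction is $(1,p_*)$, and the claim holds.

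Where $R>R_*-\varepsilon_1$, we have $\mathsf p\le p_1$ for some $p_1<p_*$. For $\alpha+\beta>0$ this follows from (11) and $R_*>0$. For $\alpha=\beta=0$ it was noted in §3.

Lemma 1 gives the first inequality in (28). It also gives $\mathcal D_R\ge-C(\psi/\mathsf p)|DR\,\xi|^2$. If $a\ge0$, then $\psi/\mathsf p$ is bounded, and the second inequality follows.

If $a<0$, then $R_0=\delta I(0)$ is finite. Since $v/\mathsf p\le\lambda_+\le C$, we have $|R-R_0|\le C\mathsf p/\psi$. For small $\varepsilon_1$ we also have $|R-R_0|\ge R_*-R$, whether or not $R_0=R_*$. This gives the second inequality.

*Case 2: $\alpha,\beta\ge1$, not both equal to $1$.* Use $R$ from §5.3. It is smooth on the compact set $\{R_*/2\le R\le R_*\}$, and $\mathcal D_R$ is strictly positive on $\ker DR$ by (20). Hence $\mathcal D_R\ge-C|DR\,\xi|^2$ there, which gives (28).

*Case 3: $\alpha=\beta=1$.* Use the same $R$. The first inequality in (28) still follows from (20). We prove (ii) directly.

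The level set $\{R=k\}$ is the zero set of
$$\ell_k=\frac uk+\frac v{k+\delta}-1,\qquad\text{and}\qquad D\ell_k\,A=D\big[(s+d_1+k)\ell_k\big].$$
Let $\Phi$ be convex and zero below $R_*/2$. Then
$$\eta=\int\Phi''(k)(\ell_k)_+\,dk$$
is a Lax entropy, with $\Theta=\int\Phi''(k)(s+d_1+k)(\ell_k)_+\,dk$.

For $R_*/2\le k\le R\le R_*$ we have $\ell_k\asymp R-k$. So, with constants independent of $\Phi$,
$$\eta\asymp\Theta\asymp\Phi(R),\qquad\mathcal D_\eta(\xi)\asymp\Phi''(R)|DR\,\xi|^2.$$
Take $\Phi(R)=((R_*-R)^{-1}-j)_+^2$ with $j\ge1/\varepsilon_1$. Then (3) gives De Giorgi's energy inequalities for $(1/Y-j)_+$, and these imply (ii). ∎

**Proof of the Theorem.** Suppose $T<\infty$. By §§5–7, $U$ is bounded. Suppose $\nabla U$ is unbounded. Rescale parabolically, without changing the amplitude, at points where $|\nabla U|$ attains its running maximum. We obtain solutions $U_k$ on expanding cylinders with
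$$|\nabla U_k|\le1,\qquad|\nabla U_k(0,0)|=1,$$
and with reaction terms $G_k\to0$.

The equation in divergence form makes the $U_k$ uniformly Hölder continuous in time. Moreover,
$$\partial_tF(U_k)=A(U_k)\big(\Delta F(U_k)+G_k\big).$$
This is a linear parabolic system for $F(U_k)$ with uniformly continuous coefficients, since the eigenvalues of $A$ are real and at least $\min(d_1,d_2)$. The $W^{2,1}_q$ estimates give locally uniform convergence of $U_k$ and $\nabla U_k$ along a subsequence.

The limit is a bounded ancient solution with $|\nabla U(0,0)|=1$, and it is smooth by Schauder theory. The invariants of §3 are bounded above on its values: by Proposition 3 if $\alpha+\beta>0$, and by $R\le u$ if $\alpha=\beta=0$. This contradicts Proposition 10.

So $U$ is bounded in $W^{1,\infty}(\Omega)$ on $[0,T)$, contradicting Amann's criterion. Hence $T=\infty$. ∎
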